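\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Th]{Definition}
\newtheorem*{Def*}{Definition}
\newtheorem*{Rem*}{Remark}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\eps}{\varepsilon}

\title{The universal size-Ramsey number of short subdivisions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H^q$ be the graph obtained by replacing each edge of $H$ with a path of length $q$. Dragani\'c, Krivelevich and Nenadov showed that some graph with $O(n^{1+1/q})$ edges is $r$-Ramsey for $H^q$ for all $n$-vertex graphs $H$ of maximum degree at most $D$. We prove that the least number of edges in such a graph is $\Theta(n^{1+1/q-2/(Dq)})$, for all fixed $D\ge3$, $q\ge1$ and $r\ge2$. The case $q=1$ shows that graphs of maximum degree $D$ have size-Ramsey number $O(n^{2-2/D})$. We also determine, up to a constant factor, the edge probability at which the binomial random graph has this Ramsey property.
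\end{abstract}

\section{Introduction}

A graph $\Gamma$ is \emph{$r$-Ramsey} for a graph $H$, written $\Gamma\to(H)_r$, if every coloring of its edges with $r$ colors produces a monochromatic copy of $H$. The least number of vertices of such a graph is the Ramsey number $R_r(H)$. The least number of edges is the \emph{$r$-size-Ramsey number} $\hat R_r(H)$, which goes back to Erd\H{o}s, Faudree, Rousseau and Schelp \cite{EFRS}.

Paths have linear size-Ramsey number, by a theorem of Beck \cite{Beck}. R\"odl and Szemer\'edi \cite{RS} showed that this fails for some graphs of maximum degree three, and Tikhomirov \cite{Tik} raised their lower bound to $n\exp(\Omega(\sqrt{\log n}))$. For $n$-vertex graphs of maximum degree $D$, Kohayakawa, R\"odl, Schacht and Szemer\'edi \cite{KRSS} proved the upper bound $n^{2-1/D+o(1)}$. It was improved for $D=3$ by Conlon, Nenadov and Truji\'c \cite{CNT} and by Dragani\'c and Petrova \cite{DP}, and for $D\ge4$ by Allen and B\"ottcher \cite{AB}. The best bound so far is due to Campos, Dahia, Marciano and Mota \cite{CDMM}:
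\begin{equation}\label{eq:CDMM}
\hat R_r(H)=O\Big(n^{2-\frac{2(D-1)}{D^2+D-4}}(\log n)^3\Big).
\end{equation}
For $D=3$ the exponent is $3/2$, as in \cite{DP}.

\subsection{Size-Ramsey numbers of subdivisions of graphs}

We write $H^q$ for the graph in which every edge of $H$ has been replaced by a path of length $q$, so that $H^1=H$. When $q$ is at least logarithmic in $|V(H)|$ and $H$ has bounded degree, $H^q$ has linear size-Ramsey number \cite{DKN2}. For constant $q$, Kohayakawa, Retter and R\"odl \cite{KRR} studied the following parameter.

\begin{Def*}
The \emph{universal size-Ramsey number} $USR(D,q,r,n)$ is the minimum of $e(\Gamma)$ over the graphs $\Gamma$ that satisfy $\Gamma\to(H^q)_r$ for every $n$-vertex graph $H$ with $\Delta(H)\le D$.
\end{Def*}

For $q\ge2$ they placed it between $n^{1+1/q-2/(Dq)+o(1)}$ and $n^{1+1/q}(\log n)^{20(q-1)}$. Dragani\'c, Krivelevich and Nenadov \cite{DKN} removed the logarithms from the upper bound. They showed that $G(N,p)$ with $N=Cn$ and $p=CN^{-1+1/q}$ is whp a suitable host graph. The exponent can now be lowered by a general theorem on random graphs \cite[Theorem~1.3]{CDMM}, which gives
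\begin{equation}\label{eq:lambda}
USR(D,q,r,n)=O\big(n^{1+\lambda}(\log n)^3\big),\qquad \lambda=\frac{\binom D2}{q\binom{D+1}2-1}.
\end{equation}
Since $\lambda>\frac1q-\frac{2}{(D+1)q}$, a polynomial gap remains. Our main result closes it.

\begin{Th}\label{main}
For all integers $D\ge3$, $q\ge1$ and $r\ge2$,
\[
USR(D,q,r,n)=\Theta(n^{\theta}),\qquad\text{where }\ \theta=1+\frac1q-\frac{2}{Dq}.
\]
\end{Th}

For example, when $D=3$ and $q=2$, the exponents in \cite{DKN}, in \eqref{eq:lambda} and in Theorem~\ref{main} are $3/2$, $14/11$ and $7/6$. The formula also holds for $D=2$. Indeed, graphs of maximum degree two are subgraphs of squares of paths, which have linear size-Ramsey number \cite{HJKMR}.

\begin{Rem*}
The lower bound is a standard counting argument (see \cite{ACKRRS}). For large even $n$ there are at least $(cn)^{Dn/2}$ labeled $D$-regular graphs on $n$ vertices, where $c=c(D)>0$ \cite{BC}. They have at least $(cn)^{Dn/2}n^{-n}$ pairwise non-isomorphic subdivisions $H^q$. A graph with $M$ edges contains at most $\binom{M}{qDn/2}\le(eM/n)^{qDn/2}$ of these. To contain them all it needs $M=\Omega(n^\theta)$.
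\end{Rem*}

Taking $q=1$ improves the exponent in \eqref{eq:CDMM} for every $D\ge 3$.

\begin{Cor}
Let $D\ge3$, $q\ge 1$ and $r\ge2$ be fixed. Every $n$-vertex graph $H$ with $\Delta(H)\le D$ satisfies $\hat R_r(H^q)=O(n^\theta)$. In particular $\hat R_r(H)=O(n^{2-2/D})$, which is $O(n^{4/3})$ for cubic graphs.
\end{Cor}

Our lower bound concerns one host for all $H$, and we do not claim that the corollary is tight for any individual graph.

The host in Theorem~\ref{main} is not a binomial random graph, but the method gives the optimal result for that model too. Let $m_2(G)$ be the maximum of $(e(J)-1)/(v(J)-2)$ over the subgraphs $J\subseteq G$ with at least three vertices.

\begin{Th}\label{random}
For all integers $D,r\ge2$ and every $\rho>1$ there is $C$ such that the following holds for $p\ge CN^{-1/\rho}$. Whp, $G(N,p)$ is $r$-Ramsey for every graph $G$ with at most $N/C$ vertices, $\Delta(G)\le D$ and $m_2(G)\le\rho$.
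\end{Th}

This was proved in \cite{CDMM} with an extra factor $(\log N)^3$ in $p$ (and for $\rho=1$ as well), and without that factor for $\rho=(D+2)/2$. The authors of \cite{CDMM} expected the factor to be unnecessary in general.

\begin{Rem*}
If $J$ has $v$ vertices and $e$ edges, then $\frac{v(J^q)-2}{e(J^q)-1}=1-\frac{e-v+1}{qe-1}$. Subject to $\Delta(J)\le D$, this is smallest for $J=K_{D+1}$. Hence $m_2(H^q)\le m_2(K_{D+1}^q)=1/(1-\lambda)$ whenever $\Delta(H)\le D$. So the theorem of \cite{DKN} holds already for $p=CN^{-1+\lambda}$. This is optimal up to the constant, because whp $G(N,cN^{-1+\lambda})$ is not Ramsey for $K_{D+1}^q$ when $c$ is small \cite{RR}.
\end{Rem*}

The proof has two new ingredients. The first is a way to pass from dense to sparse hosts with no logarithmic loss. We start from the containers of Campos and Samotij \cite{CS}. We then use a switching argument that descends from the proof of Park and Pham \cite{PP} and is close to \cite[Lemma~3.3]{CC}. Campos and Cheng \cite{CC} use many rounds of sprinkling to build a cover, which is then avoided in \cite{CDMM} by inductive counting in the style of Rosenfeld \cite{Ros}. We perform the switching inside such an induction, and need only one round.

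The second ingredient is the host. The binomial random graph is too sparse only for sets of $O(\log n)$ vertices of $H$ with few outgoing edges. We put those of bounded size into cliques, an idea used in \cite{DP}. We put the others into denser regions on which one coordinate of the vertices is constant, in the spirit of the universal graphs of Alon and Capalbo \cite{AC}. The Ramsey theorem for affine spaces makes all these structures appear in the same color.

\medskip\noindent\textbf{Notation.} We write $X_p$ for the random subset of $X$ that contains each element independently with probability $p$, and whp for ``with probability tending to $1$''. For a family $T$ of sets, $V(T)$ is their union and $c(T)$ is the number of connected components of the hypergraph $T$. Logarithms are natural, and $n$ and $N$ are assumed large.

\section{Preliminaries}

We use three classical results.

\begin{Th}[Erd\H{o}s \cite{Erd}]\label{erdos}
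For all $b,s$ and $\eps>0$ there is $w$ such that every $b$-partite $b$-uniform hypergraph with classes of size $w$ and at least $\eps w^b$ edges contains a complete $b$-partite subhypergraph with classes of size $s$.
\end{Th}

\begin{Th}[Graham, Leeb and Rothschild \cite{GLR}]\label{glr}
For every prime $b$ and all $d,r$ there is $h$ such that, in every $r$-coloring of the affine lines of $\mathbb F_b^h$, some $d$-dimensional affine subspace has all its lines in one color.
\end{Th}

\begin{Lemma}[Local lemma, see \cite{AS}]\label{lll}
Consider finitely many events, each determined by some of a collection of independent random variables. Suppose that for each event, the probabilities of the events sharing a variable with it (itself included) sum to at most $1/4$. Then with positive probability none of the events occurs.
\end{Lemma}

The next lemma is a form of the container lemma of Campos and Samotij \cite{CS}. We include the short proof.

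\begin{Lemma}\label{containers}
Let some subsets of a finite set $\Omega$ be called \emph{free}, in such a way that subsets of free sets are free. Let $0<p,\delta\le1/2$. There is a map $S\mapsto C(S)$ such that every free set $I$ has a subset $S$ with
\[
|S|\le 2p|\Omega|/\delta,\qquad I\subseteq C(S),\qquad \Pr[C(S)_p\text{ is free}]\ge e^{-2\delta p|\Omega|}.
\]
\end{Lemma}

\begin{proof}
Put $z(S)=\Pr[S\cup\Omega_p\text{ is free}]$ and $C(S)=\{x:z(S\cup\{x\})\ge(1-\delta)z(S)\}$. Take $S\subseteq I$ maximal with $z(S)\le(1-\delta)^{|S|}$. Then $I\subseteq C(S)$, and the bound on $|S|$ follows from $z(S)\ge(1-p)^{|\Omega|}$.

Let $W$ be $\Omega_p$ conditioned on $S\cup\Omega_p$ being free. Given $W\setminus\{x\}$, the element $x$ belongs to $W$ with probability $p$ if $S\cup W\cup\{x\}$ is free, and with probability $0$ otherwise. For $x\in C(S)$ the second case has probability at most $\delta$. By the chain rule and convexity, the relative entropy of $W\cap C(S)$ with respect to $C(S)_p$ is at most $\delta|C(S)|\log\frac1{1-p}\le2\delta p|\Omega|$. As $W\cap C(S)$ is always free, the last inequality follows.
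\end{proof}

We also need a local version of dependent random choice for hypergraphs (compare \cite{CFS}). A \emph{$k$-system} is a family of sets of \emph{variables}, where each variable has a \emph{type} in $[k]$ and no set contains two variables of the same type. The \emph{traces} at a variable $x$ of type $i$ are the sets containing $x$, restricted to the variables of type at most $i$.

\begin{Lemma}\label{drc}
For all $k,d$ and $\delta,\eps>0$ there is $\gamma>0$ with the following property. Let $\cY\subseteq R_1\times\dots\times R_k$ have density at least $\delta$, and take a $k$-system with at most $d$ distinct traces at each variable. Then the variables can be given random values, in increasing order of type, so that:
\begin{itemize}
\item[(a)] A variable $x$ of type $i$ is drawn uniformly from a list of at least $\gamma|R_i|$ elements of $R_i$, using its own independent source of randomness. The list is a function of the values of the other variables in the traces at $x$. This function depends only on the isomorphism class of the typed family of traces.
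\item[(b)] For each set of the system, with probability at least $1-\eps$ the values of its variables are the corresponding coordinates of a member of $\cY$.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose $1=\gamma_0\gg\gamma_1\gg\dots\gg\gamma_k=\gamma$. Let $\omega\in R_1\times\dots\times R_k$. For a set $e$ of the system, let $\omega^{e,i}$ be obtained from $\omega$ by substituting the values of the variables of $e$ of type at most $i$ into the corresponding coordinates. For $x$ of type $i$, let $L_x$ be the set of values of $x$ for which $\omega^{e,i}\in\cY$ for all $e\ni x$. Let $F_x$ be the event that $\omega_i\in L_x$ and $|L_x|<\gamma_i|R_i|$.

The set $L_x$ does not depend on $\omega_i$. So if $\omega$ and all values are uniform and independent, then $\Pr[F_x]\le\gamma_i$. There are at most $a=a(k,d)$ isomorphism classes of families of traces. By Markov's inequality we can therefore fix $\omega\in\cY$ so that, for uniform independent values, $\Pr[F_x]\le2a\gamma_i/\delta$ for every $i$ and every $x$ of type $i$.

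Now draw $x$ from $L_x$ if $|L_x|\ge\gamma_i|R_i|$, and from $R_i$ otherwise. This gives (a). The event $F_x$ involves at most $kd$ variables, all of smaller type. Its probability in this process is thus at most $2a\gamma_i\gamma_{i-1}^{-kd}/\delta\le\eps/(kd^k)$.

Let $\pi_i=\max_e\Pr[\omega^{e,i}\notin\cY]$, so that $\pi_0=0$. Suppose $\omega^{e,i-1}\in\cY$ for all $e\ni x$. Then $\omega_i\in L_x$, so $x$ is drawn from $L_x$ unless $F_x$ occurs. Hence $\pi_i\le d\pi_{i-1}+\eps/(kd^k)$, and $\pi_k\le\eps$.
\end{proof}

By (a), an event involving $j$ variables is at most $\gamma^{-j}$ times as likely as it is for uniform independent values. This remains true for the later variables after we condition on all variables of the first few types.

\section{The Proof}

We first give a general condition under which a union of random cliques is Ramsey for a graph $G$, and deduce Theorem~\ref{random}. We then decompose $H^q$ and verify the condition for the host of Theorem~\ref{main}.

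\subsection{Templates}

Fix a graph $G$ with at least one edge, and a $u$-uniform hypergraph $\cU$ on a set $V$, whose edges we call \emph{units}. A \emph{colored unit} is a unit together with an $r$-coloring of its pairs. A \emph{colored family} is a subset $\cC\subseteq\cU$ with one such coloring for each member. A set of colored units \emph{spans $G$} if, for some color, the pairs receiving that color from at least one of the units contain a copy of $G$.

\begin{Def}\label{template}
A \emph{$(\Delta,L,p_0,N)$-template} for $G$ in a colored family $\cC$ consists of a family $\cF$ of at most $N$ sets of size $u$, called \emph{pieces}, a random map $\varphi:V(\cF)\to V$, and for each piece $e$ an event ``$e$ is \emph{good}'' determined by $\varphi|_e$. We require the following.
\begin{itemize}
\item[(T1)] If $e$ is good then $\varphi(e)\in\cC$. If all pieces are good and $\varphi$ is injective, then $\varphi(\cF)$ spans $G$.
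\item[(T2)] There is a \emph{dependency graph} on $\cF$ of maximum degree less than $\Delta$, in which intersecting pieces are adjacent. If $A,B\subseteq\cF$ are disjoint and have no edge between them, then $\varphi|_{V(A)}$ and $\varphi|_{V(B)}$ are independent.
\item[(T3)] For every piece $e$,
\[
\Pr[e\text{ is not good}]+\sum_{v\in e}\sum_{v'\ne v}\Pr[\varphi(v)=\varphi(v')]\le4^{-\Delta-1}.
\]
\item[(T4)] For every nonempty $T\subseteq\cF$ there are $f\in T$ and $P\ge p_0^{-1}N\log N$ such that $\varphi(f)$ takes at most $P$ values and, for every map $\tau$,
\[
\Pr[\varphi|_{V(T)}=\tau]\le\frac{L^{|T|}\,p_0^{|T|-1}}{P\,N^{c(T)-1}}.
\]
\end{itemize}
\end{Def}

A \emph{witness} is a set of at most $N$ colored units that spans $G$ and has no vertex in more than $\Delta$ of its members. A set of colored units is \emph{free} if it contains no witness. Given $p$, put $Z(\cC)=\Pr[\cC_p\text{ is free}]$. The following lemma is the heart of the argument.

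\begin{Lemma}\label{key}
For all $u,\Delta$ and $L\ge 1$ there are $K\ge1$ and $\zeta>0$ such that the following holds for large $N$ and $p=Kp_0\le1/2$. If a colored family $\cC$ satisfies
\begin{equation}\label{eq:stable}
Z(\cC\setminus Q)\le e^{\zeta p|Q|}Z(\cC)\qquad\text{for all }Q\subseteq\cC,
\end{equation}
then there is no $(\Delta,L,p_0,N)$-template for $G$ in $\cC$.
\end{Lemma}

\begin{proof}
Put $L_1=3\Delta^22^\Delta u!\,L$, $K=2L_1$, $\beta=1/(8L_1)$ and $\zeta=\beta^2/16$. Suppose there is a template, and let $W=\cC_p$ be independent of $\varphi$. Call $A\subseteq\cF$ \emph{valid} if its pieces are good, $\varphi$ is injective on $V(A)$, and $W\cup\varphi(A)$ is free. Let $\sigma(A)$ be the probability of this event. We prove by induction on $|A|$ that
\begin{equation}\label{eq:ratio}
\sigma(A)\ge\tfrac12\sigma(A\setminus\{e\})\qquad\text{for all }e\in A.
\end{equation}
Since $\sigma(\varnothing)=Z(\cC)>0$, this gives $\sigma(\cF)>0$. That is a contradiction: if $\cF$ is valid then $\varphi(\cF)$ is a witness, by (T1) and (T2).

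Let $A'=A\setminus\{e\}$. By induction, every $B\subseteq A'$ satisfies
\begin{equation}\label{eq:ind}
2^{-N}Z(\cC)\le\sigma(B)\le2^{|A'\setminus B|}\sigma(A').
\end{equation}
We bound the probability that $A'$ is valid and $A$ is not.

\smallskip\noindent\emph{Step 1: local failures.} The event that $e$ is not good is determined by one piece. The event that a given vertex of $e$ collides with another given vertex is determined by two pieces. By (T2), each of these events is independent of the validity of a set $B\subseteq A'$ with $|A'\setminus B|\le2\Delta$. By \eqref{eq:ind} and (T3), together they contribute at most $\sigma(A')/4$.

\smallskip\noindent\emph{Step 2: few units are blocked.} Let $B\subseteq A'$, and condition on $B$ being valid. Call $U\in\cC$ \emph{blocked} if $W\cup\varphi(B)\cup\{U\}$ is not free. We claim that if $Q\subseteq\cC$, $|Q|\le P$ and $pP\ge N\log N$, then the expected number of blocked units in $Q$ is at most $\beta P$.

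We may assume $|Q|>\beta P$. Validity of $B$ implies that $W\setminus Q$ is free, and this event is independent of $W\cap Q$. By Chernoff's inequality, \eqref{eq:stable} and \eqref{eq:ind}, the conditional probability that $|W\cap Q|\le(1-\beta/2)p|Q|$ is at most
\[
\frac{Z(\cC\setminus Q)\,e^{-\beta^2p|Q|/8}}{2^{-N}Z(\cC)}\le2^Ne^{-\zeta p|Q|}\le\beta/2.
\]
So the conditional expectation of $|W\cap Q|$ is at least $(1-\beta)p|Q|$. Given $\varphi$ and $W\setminus\{U\}$, the unit $U$ lies in $W$ with probability $0$ if it is blocked and with probability $p$ otherwise. The claim follows.

\smallskip\noindent\emph{Step 3: exploration.} The remaining case is that $A'$ is valid and $e$ is good, but $W\cup\varphi(A)$ is not free. Start with $T=\{e\}$ and $A''=A$. While some $f\in A''\setminus T$ has a neighbor in $T$ in the dependency graph, do the following: if $W\cup\varphi(A''\setminus\{f\})$ is free, add $f$ to $T$, and otherwise delete $f$ from $A''$.

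At the end $T$ is connected in the dependency graph, and $A''=T\cup B_T$, where $B_T$ consists of the pieces of $A\setminus T$ with no neighbor in $T$. Moreover, the following event $\mathcal E_T$ holds:
\begin{quote}
$B_T$ is valid, the pieces of $T$ are good, and $W\cup\varphi(B_T\cup T)$ is not free, but it becomes free when any one piece is removed from $T$.
\end{quote}
On $\mathcal E_T$, the units $\varphi(f)$ with $f\in T$ are distinct, lie outside $W$, and belong to every witness contained in $W\cup\varphi(B_T\cup T)$.

\smallskip\noindent\emph{Step 4: switching.} Fix $T$ and let $j=|T|$. Take $f$ and $P$ from (T4), and let $Q$ be the set of possible values of $\varphi(f)$ in $\cC$. The three objects $W$, $\varphi|_{V(B_T)}$ and $\tau=\varphi|_{V(T)}$ are independent. Keeping the second one fixed, send each outcome $(W,\tau)$ in $\mathcal E_T$ to the pair
\[
W'=W\cup\tau(T\setminus\{f\}),\qquad U=\tau(f).
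\]
The probability of $W$ is at most $p^{1-j}$ times that of $W'$. With $W'$ in place of $W$, the set $B_T$ is valid and $U\in Q$ is blocked.

Given $(W',U)$, fix any witness $E\subseteq W'\cup\varphi(B_T)\cup\{U\}$. Every preimage $\tau$ maps the pieces of $T$ onto members of $E$, and maps $f$ onto $U$. Traverse the components of the hypergraph $T$ one piece at a time. Each component not containing $f$ has at most $N$ starting units. Each later piece has at most $\Delta$ possible units, and each piece has $u!$ bijections onto its unit. So there are at most $N^{c(T)-1}(\Delta u!)^j$ choices for $\tau$, and $\tau$ determines $W$. By (T4), Step 2 and \eqref{eq:ind},
\[
\Pr[\mathcal E_T]\le\frac{L^jp_0^{j-1}}{PN^{c(T)-1}}\cdot p^{1-j}\cdot N^{c(T)-1}(\Delta u!)^j\cdot\beta P\,\sigma(B_T)
\le\beta\,(2^\Delta\Delta u!\,L)^jK^{1-j}\sigma(A').
\]
The dependency graph has at most $(3\Delta)^j$ connected sets of size $j$ containing $e$. Hence
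\[
\sum_T\Pr[\mathcal E_T]\le\beta\sigma(A')\sum_{j\ge1}L_1^jK^{1-j}=\sigma(A')/4.
\]
Together with Step 1 this proves \eqref{eq:ratio}.
\end{proof}

\begin{Prop}\label{transfer}
For all $u,r,\Delta,L$ and $\alpha>0$ there is $C$ such that the following holds for large $N$ and $p'=Cp_0\le1/2$. Suppose that every colored family $\cC\subseteq\cU$ with $|\cC|\ge(1-\alpha)|\cU|$ has a $(\Delta,L,p_0,N)$-template for $G$. Then the union of the cliques on the members of $\cU_{p'}$ is $r$-Ramsey for $G$ with probability at least $1-e^{-\alpha p'|\cU|/4}$.
\end{Prop}

\begin{proof}
Take $K$, $\zeta$ and $p=Kp_0$ from Lemma~\ref{key}. We first show that
\begin{equation}\label{eq:tail}
Z(\cC_0)<e^{-\alpha\zeta p|\cU|/2}\quad\text{for every colored family with }|\cC_0|\ge(1-\alpha/2)|\cU|.
\end{equation}
Suppose not, and choose $\cC\subseteq\cC_0$ maximizing $\log Z(\cC)+\zeta p|\cC|$. Comparing with $\cC_0$ gives $|\cC|\ge(1-\alpha)|\cU|$. Comparing with subsets of $\cC$ gives \eqref{eq:stable}. This contradicts Lemma~\ref{key}.

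Apply Lemma~\ref{containers} to the set $\Omega$ of all colored units, with $\delta=\alpha\zeta|\cU|/(4|\Omega|)$. This is a constant, since $|\Omega|=r^{\binom u2}|\cU|$. A coloring of the host with no monochromatic $G$ turns $\cU_{p'}$ into a free set $I$. Let $S\subseteq I\subseteq C(S)$ be given by the lemma. By \eqref{eq:tail}, at least $\alpha|\cU|/2$ units have no coloring in $C(S)$. None of these belongs to $\cU_{p'}$, whereas the $|S|$ distinct units of $S$ all do. With $j_0=2p|\Omega|/\delta$, the probability that such an $S$ exists is at most
\[
\sum_{j\le j_0}\binom{|\Omega|}{j}(p')^{j}\,e^{-\alpha p'|\cU|/2}\le\Big(\frac{ep'|\Omega|}{j_0}\Big)^{j_0}e^{-\alpha p'|\cU|/2}\le e^{-\alpha p'|\cU|/4},
\]
provided that $p'/p=C/K$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{random}]
We may assume that $G$ has no isolated vertices. Let $\cU=\binom{[N]}2$, $p_0=N^{-1/\rho}$, $R=R_r(K_{D+1})$ and $\alpha=1/(2R^2)$. Let $\cC$ be a colored family with $|\cC|\ge(1-\alpha)|\cU|$. At least half of all $R$-tuples of vertices form cliques in $\cC$. So for some color, the set $\cY\subseteq[N]^{D+1}$ of ordered cliques in that color has density bounded below in terms of $D$ and $r$.

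Let $\cF=E(G)$, and give the vertices types by a proper $(D+1)$-coloring. Let $\varphi$ be the assignment from Lemma~\ref{drc}, and call an edge good if the event in (b) holds for it. Then (T1) holds. By (a), so does (T2), with $\Delta$ depending only on $D$. Taking $\eps$ small and then $N/v(G)$ large gives (T3).

Each component of a set $T$ of edges, with $v$ vertices and $e$ edges, satisfies $N^vp_0^e\ge N^2p_0\ge N\log N$. Hence $N^{|V(T)|}p_0^{|T|}\ge N^2p_0N^{c(T)-1}$, and (T4) holds with $P=N^2$ and $L=\gamma^{-2}$. By Proposition~\ref{transfer}, the failure probability for $G$ is $\exp(-\Omega(N^{2-1/\rho}))$. A union bound over the $e^{O(N\log N)}$ choices of $G$ completes the proof.
\end{proof}

\subsection{Decomposing a subdivision}\label{sec:dec}

Let $H$ be a $D$-regular graph on at most $n$ vertices, where $D\ge3$, and let $G=H^q$. Put $\eta=1/(Dq)$. Then $\theta$ is a multiple of $\eta$, and $1+\eta\le\theta\le2-2/D$. Fix integers
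\begin{equation}\label{eq:ts}
t\ge18D/\eta,\qquad s\ge Dq+4t/\eta,
\end{equation}
and put $\eps_1=\eta/(s+3)$, $s_1=2Dq/\eps_1$ and $\eps_2=\eta/(4s_1\log n)$. Let $\partial Y$ be the number of edges of $H$ leaving $Y\subseteq V(H)$.

Among all families of disjoint subsets of $V(H)$, each of size at least two, choose one maximizing
\[
\sum_S\big(\theta-\partial S/D-\eps_1|S|\big).
\]
Call its members \emph{parts}. A vertex of $H$ in no part is \emph{loose}, and a subset of $V(H)$ is \emph{closed} if it splits no part. A \emph{link} is the path of $G$ that replaces an edge of $H$ not contained in a part. The \emph{pieces} are the sets $V(H[S]^q)$ for the parts $S$, together with the individual edges of the links. Two pieces share at most one vertex. For closed $Y$, let $F(Y)$ be the set of pieces that make up $H[Y]^q$, and define
\[
\nu(Y)=\partial Y/D+\sum_{\text{parts }S\subseteq Y}(\theta-\partial S/D).
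\]
This function is submodular, and its values are multiples of $\eta$.

Next, among all families of disjoint closed sets, each of size at least two, choose one maximizing
\[
\sum_X\big(\theta-\eta/2-\nu(X)-\eps_2|X|\big).
\]
Call its members \emph{clusters}. For a cluster $X$ and a set $T$ of pieces, write $\widehat X=V(F(X))$ and $T_X=T\cap F(X)$.

\begin{Lemma}\label{basic}
\begin{itemize}
\item[(a)] If $X$ is a part or a cluster, then $\partial X<D\theta<2D$, and $H[X]$ is connected with minimum degree greater than $D/2$. Every piece has at most $s_1$ vertices.
\item[(b)] If $Y$ is closed, $|Y|\ge2$ and $\nu(Y)<\theta$, then $|F(Y)|>s$.
\item[(c)] Every cluster $X$ satisfies $\nu(X)<\theta$ and $s<|F(X)|=O(\log n)$.
\end{itemize}
\end{Lemma}

\begin{proof}
In a maximizing family every summand is nonnegative. So a part $S$ has $\partial S/D<\theta$ and $|S|\le2/\eps_1$, which bounds the size of the pieces and shows $\nu\ge0$. Also $|S|\ge3$, since a set of size two has $\partial S/D\ge2-2/D$. Deleting a vertex with at most $D/2$ neighbors in $S$ would increase the summand. So would passing to a proper component. This proves (a) for parts.

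For (b), let $Y$ contain $j$ loose vertices. Replacing the parts inside $Y$ by $Y$ itself does not increase the first sum, which gives $\nu(Y)\ge\theta-\eps_1j$. As $\nu(Y)\le\theta-\eta$, we get $j\ge s+3$. Counting edges at loose vertices gives $Dj\le\partial Y+2|F(Y)|$, and $\partial Y<2D$. Thus $|F(Y)|>s$.

Nonnegativity of the summands in the second sum, together with (b), gives (c). Finally, (a) follows for clusters as it did for parts, by deleting a loose vertex or passing to a component.
\end{proof}

For a set $T$ of pieces define
\[
\nu(T)=|V(T)|-\sum_{e\in T}(|e|-\theta).
\]
This is again a multiple of $\eta$. It is additive over components, and it equals $\theta$ for a single piece.

There is a useful second formula for it. A \emph{half-edge} is a vertex of $G$ together with an incident edge. If $x_0\dots x_q$ replaces an edge of $H$, traversed in either direction, give $(x_i,x_ix_{i+1})$ the weight $1/D+i(\theta-1)$. All weights lie in $[1/D,1]$. They sum to $1$ at each vertex and to $2-\theta$ on each edge. Call a half-edge \emph{missing} from $T$ if its vertex is in $V(T)$ but its edge lies in no piece of $T$. Summing the weights over $V(T)$ gives
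\begin{equation}\label{eq:weights}
\nu(T)=(\text{weight of the missing half-edges})+\sum_{S}(\theta-\partial S/D),
\end{equation}
where $S$ ranges over the parts whose piece is in $T$. In particular $\nu(F(Y))=\nu(Y)$ if $H[Y]$ has no isolated vertex. Also, deleting a link whose ends remain covered increases $\nu$ by $2/D$.

\begin{Lemma}\label{tight}
Let $T$ be a set of pieces with $2\le|T|\le\log n$ and $\nu(T)\le\theta$. Then one of the following holds.
\begin{itemize}
\item[(i)] $|T_X|\ge s-Dq$ for some cluster $X$.
\item[(ii)] $\nu(T)=\theta$, and no piece outside $T$ has two vertices in $V(T)$. Moreover $V(T)$ meets $\widehat X$ for at most one cluster $X$, and in that case $V(T)\cap\widehat X=V(T_X)$ and $\nu(T_X)=\theta$.
\end{itemize}
\end{Lemma}

\begin{proof}
Choose a nonempty $T'\subseteq T$ minimizing $\nu$, with $T'=T$ if possible. Then $|T'|\ge2$. Every piece of $T'$ shares at least two vertices with the others, since otherwise deleting it would decrease $\nu$ by at least $\theta-1$. So $T'$ contains each link entirely or not at all.

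Let $Y=V(T')\cap V(H)$. Suppose that $v\in Y$ is covered in $T'$ only by links, say $d$ of them. Deleting these links leaves their other ends covered and changes $\nu$ by $2d/D-1$. Hence $d\ge D/2$, and $v$ is loose by Lemma~\ref{basic}(a). It follows that $Y$ is closed, that every loose vertex of $Y$ has at least $D/2$ neighbors in $Y$, and that $T'$ is $F(Y)$ with some number $z$ of links removed. We have $\nu(Y)=\nu(T')-2z/D$, so $z<D$.

Assume that (i) fails, and let $X_1,\dots,X_j$ be the clusters meeting $Y$. Then $|F(Y\cap X_i)|\le s$. A loose vertex of $Y\cap X_i$ has more than $D/2$ neighbors in $X_i$, so it has one in $Y\cap X_i$. Thus $H[Y\cap X_i]$ has no isolated vertex, and Lemma~\ref{basic}(b) gives $\nu(Y\cap X_i)\ge\theta$.

Replace $X_1,\dots,X_j$ by the single set $Y\cup X_1\cup\dots\cup X_j$. We have $\eps_2|Y|\le\eta/4$. By submodularity, the sum defining the clusters increases by at least
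\[
\big(\theta-\nu(Y)\big)+\sum_{i=1}^j\big(\nu(Y\cap X_i)-\theta\big)+\frac{(j-1)\eta}2-\frac\eta4.
\]
This cannot be positive. Each bracket is a nonnegative multiple of $\eta$, so all of them vanish, and $j\le1$. Therefore $\nu(Y)=\theta$, $z=0$ and $T=T'=F(Y)$. Now (ii) follows.
\end{proof}

The next function will measure how many placements $T$ is expected to have in the host. With $x^+=\max\{x,0\}$, put
\[
g_X(T)=\sum_{e\in T_X}(|e|-1)-|V(T)\cap\widehat X|,\qquad
g(T)=\sum_Xg_X(T)-\sum_e\big(|e\cap V(T)|-1\big)^+,
\]
where the last sum is over the pieces $e\notin T$ that belong to no $F(X)$. Let $\psi(T)=\nu(T)+g(T)/t$.

\begin{Lemma}\label{psi}
Every single piece $f$ satisfies $\theta-2/t\le\psi(f)\le\theta$. Every nonempty set $T$ of pieces contains a piece $f$ with
\[
\psi(T)\ge\psi(f)+c(T)-1-2|T|/\log n.
\]
\end{Lemma}

\begin{proof}
For a single piece, $-g(f)$ is the number of sets $\widehat X$ that it meets. This is $1$ if $f\in F(X)$ for some $X$, and at most $2$ in any case.

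For a cluster $X$, let $\iota=|(V(T)\cap\widehat X)\setminus V(T_X)|$, and let $\mu_X$ count the half-edges missing from $T$ whose edge lies in $H[X]^q$. By definition,
\begin{equation}\label{eq:gX}
g_X(T)=(\theta-1)|T_X|-\nu(T_X)-\iota.
\end{equation}
By \eqref{eq:weights}, $\nu(T_X)+\iota\le\nu(X)+\mu_X$. So $g_X(T)\ge\eta|T_X|-2-\mu_X$. If $V(T)$ meets $\widehat X$ and $\mu_X=0$, then $T_X=F(X)$ by connectivity, and $\eta|T_X|\ge\eta s\ge4$. In all cases, therefore, $g_X(T)\ge\eta|T_X|/2-3\mu_X$.

The last sum in the definition of $g(T)$ is at most the number of missing half-edges not counted by any $\mu_X$. By \eqref{eq:weights} there are at most $D\nu(T)$ missing half-edges in total. Hence
\[
\psi(T)\ge\psi^*(T):=\Big(1-\frac{3D}t\Big)\nu(T)+\frac{\eta}{2t}\sum_X|T_X|.
\]
The function $\psi^*$ is nonnegative and additive over components.

Let $T$ be connected. If $|T|>\log n$, then $\psi^*(T)\ge\theta-2|T|/\log n$ trivially. If $\nu(T)\ge\theta+\eta$, or if Lemma~\ref{tight}(i) holds, then $\psi^*(T)\ge\theta$ by \eqref{eq:ts}. In these cases any $f$ will do. Otherwise $T$ is a single piece, and we take $f=T$, or it satisfies Lemma~\ref{tight}(ii). In the latter case, if $V(T)$ meets no $\widehat X$ then $\psi(T)=\theta$. If it meets $\widehat X$, then $g(T)=g_X(T)\ge-1$ by \eqref{eq:gX}, and any $f\in T_X$ will do.

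In all of these cases $\psi^*(T)\ge\theta-\eta/3-2|T|/\log n$. So a set $T$ with $c\ge2$ components satisfies
\[
\psi(T)+2|T|/\log n\ge c(\theta-\eta/3)\ge\theta+c-1,
\]
and again any $f$ will do.
\end{proof}

Adding new vertices to a piece, belonging to no other piece, changes none of $\nu(T)$, $g(T)$ and $c(T)$.

\subsection{Proof of Theorem~\ref{main}}

Only the upper bound remains. A graph of maximum degree at most $D$ is contained in a $D$-regular graph with at most $2^D$ times as many vertices. So it suffices to treat $G=H^q$ for $D$-regular graphs $H$ on at most $n$ vertices.

\paragraph{Constants.} Let $\chi=(D+1)^2$, and let $b\ge R_r(K_\chi)$ be prime. Take $h$ from Theorem~\ref{glr} for dimension $4D+3$ and $r2^b$ colors. Let $\cL$ be the set of affine lines of $\mathbb F_b^h$. Choose $t>|\cL|$ and $s$ satisfying \eqref{eq:ts}, which determines $s_1$. Take $w$ from Theorem~\ref{erdos} for $b$, $s_1$ and density $r^{-b^2}/(4|\cL|)$. Put $u=bw$ and $\alpha=1/(4|\cL|^2)$. Finally let $N=m^t$, where $m$ is an integer with $C_0n\le N\le2C_0n$, and $C_0$ is a large constant chosen below.

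\paragraph{The host.} For each point $a\in\mathbb F_b^h$ take a set $V_a$ of $N$ vertices. A vertex of $V_a$ is specified by an \emph{$\ell$-coordinate} in $[m]$ for each line $\ell\ni a$, and by one further coordinate whose range makes the total equal to $N$. A \emph{unit on $\ell$} consists of $w$ vertices from each $V_a$ with $a\in\ell$, all having the same $\ell$-coordinate. Let $\cU$ be the set of all units, and put
\[
p_0=N^{\theta-u}m^{u-1}.
\]
Then $p_0=o(1)$. Since $|\cU|=|\cL|\,m\binom{N/m}{w}^b$, we have $p_0|\cU|=\Theta(N^\theta)$.

We shall construct a template for $G$ in every colored family $\cC$ with $|\cC|\ge(1-\alpha)|\cU|$, with $\Delta$ and $L$ independent of $H$, $\cC$ and $n$. This suffices. By Proposition~\ref{transfer}, the union of the cliques on $\cU_{Cp_0}$ then fails to be Ramsey for $G$ with probability $\exp(-\Omega(n^\theta))$. There are only $e^{O(n\log n)}$ graphs $H$, and whp this union has $O(n^\theta)$ edges.

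\paragraph{Frames.} A \emph{frame} consists of the following entries:
\begin{itemize}
\item a value $y_\ell\in[m]$ for each line $\ell$;
\item a value $z_a$ of the further coordinate for each point $a$;
\item for each line $\ell$, each $a\in\ell$ and each $2\le i\le w$, a choice $z_{\ell,a,i}$ of all coordinates of a vertex of $V_a$ except its $\ell$-coordinate.
\end{itemize}
The frames form a product $R_1\times\dots\times R_k$ with $k$ constant. A frame determines a vertex $v_a\in V_a$, with coordinates $z_a$ and $(y_\ell)_{\ell\ni a}$. For each line $\ell$ it also determines vertices $v_{\ell,a,1}=v_a$ and $v_{\ell,a,i}=(y_\ell,z_{\ell,a,i})$ for $i\ge2$. Let $U_\ell$ be the set of the vertices $v_{\ell,a,i}$.

Two points lie on only one line. So in a uniformly random frame, given $y_\ell$, the vertices $v_{\ell,a,i}$ are independent and uniform among the vertices of their classes with $\ell$-coordinate $y_\ell$. Up to an error $o(1)$, the set $U_\ell$ is therefore a uniform unit on $\ell$, and $(v_a)_{a\in\ell}$ is a uniform transversal of it.

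Call a transversal of a colored unit \emph{extendable} if $\chi$ of its vertices lie in a monochromatic complete $\chi$-partite graph whose classes are $s_1$-subsets of the corresponding classes of the unit. At most a $1/(4|\cL|)$ fraction of the transversals are not extendable. Otherwise Theorem~\ref{erdos} gives a complete $b$-partite hypergraph, with classes of size $s_1$, of non-extendable transversals that all have the same color pattern. This pattern contains a monochromatic $K_\chi$, so these transversals are extendable after all.

At most a $1/(4|\cL|)$ fraction of the units on a given line lie outside $\cC$. So with probability at least $1/3$, every $U_\ell$ is in $\cC$ and has an extendable transversal $(v_a)_{a\in\ell}$. By the pigeonhole principle we can fix, for each $\ell$, a color $c_\ell$, a set $P_\ell\subseteq\ell$ of $\chi$ points, and $s_1$-sets $J_{\ell,a}\subseteq[w]$ containing $1$, such that the set $\cY$ of frames with the following property has density at least a constant $\delta>0$:
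\begin{quote}
For every $\ell$ we have $U_\ell\in\cC$, and $U_\ell$ gives the color $c_\ell$ to all pairs $v_{\ell,a,i}v_{\ell,a',i'}$ with distinct $a,a'\in P_\ell$ and with $i\in J_{\ell,a}$, $i'\in J_{\ell,a'}$.
\end{quote}

\paragraph{Choosing one color.} The \emph{position} of a point on a line is its entry in the first coordinate of $\mathbb F_b^h$ that is not constant on the line. Color $\ell$ by $c_\ell$ together with the set of positions of $P_\ell$. Theorem~\ref{glr} gives an affine subspace of dimension $4D+3$ whose lines all have the same color $c$ and the same position set $\Pi\subseteq\mathbb F_b$.

Parametrize this subspace by the pivot coordinates of an echelon basis of its direction. On each of its lines, the first non-constant coordinate is a pivot. Hence any two distinct points with parameters in $\Pi^{4D+3}$ belong to $P_\ell$, where $\ell$ is the line through them.

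As $|\Pi|\ge2$, we can choose affinely independent vectors $\mathbf e_1,\dots,\mathbf e_{4D+2}\in\Pi^{4D+2}$. Let $\ell_j=\{(x,\mathbf e_j):x\in\mathbb F_b\}$. These lines are pairwise disjoint, and
\begin{equation}\label{eq:lines}
\text{a line through points of two different $\ell_j$ meets $\textstyle\bigcup_j\ell_j$ in no other point.}
\end{equation}

\paragraph{Assigning lines to pieces.} Take the pieces and clusters of Section~\ref{sec:dec}. Partition $V(G)$ into \emph{groups}: the sets $\widehat X$, the pieces coming from parts outside all clusters, and the remaining single vertices. A piece is \emph{inner} if it lies in a group. Otherwise it is an \emph{outer} edge, joining two groups. Each group meets fewer than $2D$ outer edges. So we can label the groups by $j\in[4D+2]$ in such a way that adjacent groups get different labels, and a group gets a label $j\le2D+1$ exactly when it comes from a cluster.

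Call a vertex of $G$ \emph{main} if it lies on a link. A piece has fewer than $2D$ main vertices, and only main vertices lie in several pieces. Choose $x(v)\in\Pi$ greedily for the main vertices, so that two of them get different values if they share a piece or are within distance two in $G$. This is possible because $|\Pi|=(D+1)^2$. Extend $x$ to a proper coloring of $G$. Give $v$ the point $a(v)=(x(v),\mathbf e_j)$, where $j$ is the label of its group.

An inner piece is assigned the line $\ell_j$ of its group. An outer edge $vv'$ is assigned the line through $a(v)$ and $a(v')$. By \eqref{eq:lines}, two intersecting pieces have the same line only if both belong to the same $F(X)$.

A piece with line $\ell$ has $u$ \emph{slots} $(a,i)\in\ell\times[w]$. Put each of its main vertices $v$ into the slot $(a(v),1)$. Put its other vertices $v$ into distinct slots $(a(v),i)$ with $i\in J_{\ell,a(v)}\setminus\{1\}$. Fill the remaining slots with new vertices. Let $\cF$ be the family of these enlarged pieces, and enlarge the sets $\widehat X$ accordingly. We have $|\cF|\le Dqn\le N$, and every piece meets fewer than $2D^2$ others. Distances between pieces refer to this intersection graph.

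\paragraph{The random map.} A vertex in a slot $(a,1)$ receives one variable of type $z_a$ and one of type $y_\ell$ for each $\ell\ni a$. A vertex in a slot $(a,i)$ with $i\ge2$, in a piece with line $\ell$, receives variables of types $y_\ell$ and $z_{\ell,a,i}$. For each piece, with line $\ell$ say, identify the variables of type $y_\ell$ of all its vertices. Values of the variables then define a map $\varphi:V(\cF)\to\bigcup_aV_a$. The variables of a piece with line $\ell$ correspond bijectively to the entries of a frame that determine $U_\ell$. In particular they form a $k$-system.

By connectivity, all vertices of $\widehat X$ share one \emph{cluster variable} $y_X$. By \eqref{eq:lines}, the cluster variables are exactly the variables of the types $y_{\ell_j}$ with $j\le2D+1$. Order the types so that these come first. Then there are at most $2D+1$ traces at $y_X$: the trace $\{y_X\}$, and one for each outer edge meeting $\widehat X$. Any other variable occurs in at most $2D^2$ pieces, which are pairwise at distance at most two.

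Apply Lemma~\ref{drc} with $d=2D^2$ and a small constant $\eps$, obtaining $\gamma$. Call a piece good if the event in (b) holds for it. In a good piece, all edges of $G$ receive the color $c$, so (T1) holds. Given the cluster variables, $\varphi|_e$ is determined by the sources of randomness of the other variables in the ball of radius $2k$ around $e$. So once the cluster variables are fixed, (T2) holds if we join pieces at distance at most $4k+2$. The resulting $\Delta$ does not depend on $\eps$.

\paragraph{Fixing the cluster variables.} In this paragraph $O(1)$ depends only on $k$ and $D$. Let $B_e$ be the event that the conditional probability that $e$ is not good, given the cluster variables, exceeds $\sqrt\eps$. Markov's inequality gives $\Pr[B_e]\le\sqrt\eps$.

By Lemma~\ref{drc}(a), $B_e$ is determined by the isomorphism class of the ball of radius $2k$ around $e$, with its typed variables, and by the values of the $O(1)$ cluster variables in that ball. A ball that involves $y_X$ either contains an outer edge meeting $\widehat X$ or lies inside $F(X)$. There are $O(1)$ balls of the first kind and $O(1)$ isomorphism classes of the second. So $y_X$ affects only $O(1)$ \emph{distinct} events $B_e$. Also, each cluster variable depends on $O(1)$ sources of randomness, and each source affects $O(1)$ cluster variables.

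Let $n_j$ be the number of clusters with $j$ pieces. Give each such cluster an independent uniform tag in $\{1,\dots,\lceil C_1n_j/m\rceil\}$. Two clusters with $j$ pieces have both the same value and the same tag with probability at most $1/(\gamma C_1n_j)$. Take $\eps$ small and then $C_1$ large. By Lemma~\ref{lll} we can fix the cluster variables and the tags so that there is no such coincidence and no $B_e$ occurs. From now on $\varphi$ is conditioned on these values. Every piece is good with probability at least $1-\sqrt\eps$. By Lemma~\ref{basic}(c), the clusters with any one value have at most
\begin{equation}\label{eq:load}
\sum_jj\lceil C_1n_j/m\rceil\le C_1Dqn/m+O(\log^2n)=O(n/m)
\end{equation}
pieces in total.

\paragraph{Verifying (T3).} Suppose first that the remaining variables are uniform and independent. Two distinct vertices then collide with probability at most $1/N$, unless they lie in a common piece or in clusters with the same value. In those cases the probability is at most $m/N$. For $\varphi$ these bounds grow by a factor of at most $\gamma^{-2k}$. By \eqref{eq:load}, the double sum in (T3) is $O(n/N)+o(1)$, with an implied constant independent of $C_0$. So (T3) holds if $\sqrt\eps\le4^{-\Delta-2}$ and $C_0$ is large.

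\paragraph{Verifying (T4).} For $T\subseteq\cF$, let $P(T)$ be the product of the sizes of the ranges of the unfixed variables of its pieces. Each vertex of $V(T)$ has $N$ possible images. A piece $e$ outside the clusters identifies $|e\cap V(T)|$ coordinates with range $[m]$, and a cluster $X$ fixes $|V(T)\cap\widehat X|$ of them. Comparing with the definitions of $p_0$ and $g$, we get
\[
P(T)\,p_0^{|T|}=N^{\nu(T)}m^{g(T)}=N^{\psi(T)}.
\]
Take $f\in T$ from Lemma~\ref{psi}, and put $P=P(\{f\})$. Then $\varphi(f)$ takes at most $P$ values, and $p_0P\ge N^{\theta-2/t}\ge N\log N$. Since $N\le n^2$, every map $\tau$ satisfies
\[
\Pr[\varphi|_{V(T)}=\tau]\le\frac{\gamma^{-k|T|}}{P(T)}=\gamma^{-k|T|}p_0^{|T|}N^{-\psi(T)}\le\frac{(e^4\gamma^{-k})^{|T|}\,p_0^{|T|-1}}{P\,N^{c(T)-1}}.
\]
This is (T4) with $L=e^4\gamma^{-k}$. We have constructed the required template, and Theorem~\ref{main} is proved. \qed

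\end{document}
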